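# Short proofs of the Florio–Hryniewicz right-handedness theorems, and the sharp pinching constant

Claude

*Autonomous unpublished manuscript*

## 1. Statements

Let $\phi^t$ be the flow of a smooth nowhere vanishing vector field $X$ on the oriented sphere $S^3$. We use Ghys's notion of right-handedness [G] in the form given by Florio and Hryniewicz [FH, §2.2].

Take recurrent points $p,q$ on distinct orbits, and let $T,S\to\infty$ with $\phi^Tp\to p$ and $\phi^Sq\to q$. Close the arcs $\phi^{[0,T]}p$ and $\phi^{[0,S]}q$ by short geodesics of an auxiliary metric in which the flow lines near $p$ and $q$ are geodesic. Perturb the closing arcs, arbitrarily little in $C^1$, to get disjoint loops $a,b$. The flow is *right-handed* if two conditions hold.

- **(R1)** For any two ergodic probability measures not carried by the same periodic orbit, $\liminf \operatorname{lk}(a,b)/(TS)>0$ for almost every $(p,q)$.
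- **(R2)** Along every periodic orbit, the linearised flow has positive rotation number in the Seifert framing.

We count rotation in turns per period. For any framing of a periodic orbit,

$$\text{Seifert rotation}=\text{rotation in the framing}+\operatorname{lk}(\text{orbit},\text{its push-off}).\tag{1}$$

Let $\Sigma$ be a disc-like global surface of section, co-oriented by $X$, with boundary $\gamma_0$. It is *$\partial$-strong* if every nonzero normal vector along $\gamma_0$, moved by the linearised flow, passes through $T\Sigma$ infinitely often in both time directions, always transversally.

Fix a global positive frame of $TS^3/\mathbb RX$. Let $\Delta\Theta(T,u)$ be the angle through which a nonzero normal vector $u$ at $x\notin\gamma_0$ turns in time $T$. Prolong $\phi^{[0,T]}x$ at both ends until it meets $\Sigma$, close it inside $\Sigma$, and let $n(T,x)$ be its linking number with $\gamma_0$. Put

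$$\kappa=\liminf_{T\to\infty}\ \inf_{x,u}\ \frac{\Delta\Theta(T,u)}{n(T,x)}.$$

**Theorem A.** *Suppose $\Sigma$ is $\partial$-strong and induces the flow orientation on $\gamma_0$. If $\kappa>2\pi$, the flow is right-handed.*

This contains the criterion [FH, Theorem 1.13] for dynamically convex Reeb flows. There $\kappa(\gamma_0)$ is defined by means of such a disc, and the orientation condition follows from Stokes' theorem.

A metric on $S^2$ is *$\delta$-pinched* if $K_{\min}/K_{\max}\ge\delta$. The double cover $S^3$ of $T^1S^2$ is oriented by the contact form.

**Theorem B.** *If $\delta>0.64$, the geodesic flow of a $\delta$-pinched metric lifts to a right-handed flow on $S^3$.*

**Theorem C.** *The same holds for every $\delta>1/4$.*

**Previous results.** Florio and Hryniewicz proved Theorem B for $\delta>\delta_*\approx0.719$ [FH, Theorem 1.2]. I know of no other proof of either of their theorems. Dehornoy and Rechtman [DR], working in $T^1S^2$, reached $\delta>1/4$ for spheres of revolution and showed that $1/4$ cannot be lowered. They record the general case as a conjecture of Florio and Hryniewicz.

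**What is new.** The proof of Theorem A keeps the plan of [FH]: express linking as winding, then compare secants with tangents. Each technical step is replaced.

- The identity $Av=\alpha v+\beta\bar v$ compares the two frames. It replaces the construction of a special frame, Brouwer's translation theorem and a self-linking theorem.
- A sum along diagonals replaces the bookkeeping with common multiples and long and short intervals.
- Florio's mean value theorem, whose proof takes up most of [F], is proved in a paragraph.

Theorem B is proved directly, by counting crossings. It needs no disc-like section, dynamical convexity or holomorphic curves. No lemma of [FH] is used anywhere.

Both theorems of [FH] are proved by the end of §4. Section 5 is a supplement that refines the count to give Theorem C.

## 2. Two lemmas

Let $f$ be a smooth orientation-preserving embedding of a convex open set $U\subset\mathbb C$ into $\mathbb C$. The secant quotients $(f(w)-f(z))/(w-z)$, together with their limits $Df(z)v/v$, admit a continuous argument $W$. Indeed, the space of triples $(z,v,r)$ with $|v|=1$, $r\ge0$ and $z,z+rv\in U$ deformation retracts to a circle of directions, on which the quotient has degree $0$.

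If $f$ ends an isotopy $f_s$ starting at the identity, we may take $W$ to be the angle through which $f_s(w)-f_s(z)$, or $Df_s(z)v$, turns.

**Lemma 1** (Florio). *Every secant value of $W$ lies between two tangent values.*

*Proof.* We use polar coordinates about one endpoint, as in [F], and then Hopf's secant map. Write

$$\Gamma(t)=\frac{f(z+t(w-z))-f(z)}{w-z}=t\,e^{u(t)},\qquad 0\le t\le1,$$

with $u$ smooth and $\operatorname{Im}u(t)=W(z,z+t(w-z))$. For $0<s<t\le1$ put

$$Q(s,t)=1+\frac{u(t)-u(s)}{\log t-\log s}.$$

This is nonzero because $\Gamma(s)\ne\Gamma(t)$. It extends continuously to the closed triangle, with $Q(0,t)=1$ and $Q(t,t)=1+tu'(t)=\Gamma'(t)e^{-u(t)}\neq0$. Choose the continuous argument of $Q$ that vanishes at $s=0$. The tangent value of $W$ at $t$ is then $\operatorname{Im}u(t)+\arg Q(t,t)$.

Let $t$ minimise $\operatorname{Im}u$. Then $\operatorname{Im}Q(s,t)\le0$ for all $s\le t$, so $\arg Q(t,t)\in[-\pi,0]$. The tangent value at $t$ is therefore at most $\operatorname{Im}u(1)=W(z,w)$. A maximum of $\operatorname{Im}u$ gives the opposite inequality. ∎

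In both proofs, the complement of one or two periodic orbits will be identified with $\mathbb R/\mathbb Z\times V$, where $V$ is an open disc or $\mathbb C/\mathbb Z$. The first coordinate increases along orbits, and $\{0\}\times V$ is a smooth transversal with return times bounded above and away from zero. Let $p,q$ lie in this complement, and let $z,w$ be the points where their orbits last met the transversal.

**Lemma 2.** *The loops $a,b$ deform disjointly to closed braids made of $m\asymp T$ and $n\asymp S$ turns of the orbits of $z$ and $w$, followed by a closing stage. In that stage one strand of each braid moves along a short arc, the others stand still, and each strand of $a$ winds by less than $2\pi$ around each strand of $b$.*

The closing stage thus contributes only $O(m+n)$ to the sums below.

*Proof.* A generic perturbation makes each closing arc miss the other orbit. Slide both arcs along the flow into the transversal. They stay near disjoint compact orbit arcs, so the loops remain disjoint. Now traverse the closing arcs while all other strands wait.

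In a flow box, the transverse part $\zeta$ of a unit-speed geodesic satisfies $|\ddot\zeta|\le C|\dot\zeta|$, because flow lines are geodesic. So a short geodesic projects either to a point or to an arc with nearly constant tangent direction. In both cases the winding bound holds for all sufficiently small $C^1$ perturbations. ∎

## 3. Proof of Theorem A

**Coordinates.** Blow up $\gamma_0$, replacing each of its points by the circle of normal rays (cf. [Fr]). This gives a compact manifold $M$ and a smooth map $\Psi:M\to S^3$. The flow lifts smoothly to $M$ and acts on $\partial M$ by its linearisation.

Being $\partial$-strong means that $\Sigma$ lifts to a disc that is transverse to the flow up to the boundary and meets every orbit in both time directions. So $M$ is an oriented disc bundle over the circle, and we may write

$$M=\mathbb R/\mathbb Z\times\overline{\mathbb D},\qquad \Sigma=\{s=0\},\qquad ds(X)>0,$$

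compatibly with orientations. The orbits are the curves $(s,h_s(z))$, and $h=h_1$ is the return map.

A positively oriented circle of rays has intersection number $+1$ with $\Sigma$. After a twist $(s,z)\mapsto(s,e^{2\pi \mathrm ijs}z)$ with $j\in\mathbb Z$, we may assume that $z$ has degree $0$ on it. The circles $z=\text{const}$ on a torus near $\partial M$ are then parallel meridians of $\gamma_0$, hence unlinked. So the linking number of two closed braids is their total mutual winding divided by $2\pi$.

**Comparing frames.** For $v\in\mathbb C$, let $A(s,z)v\in\mathbb C$ be $D\Psi(0,v)$ modulo $X$, read in the global frame. Write

$$Av=\alpha v+\beta\bar v.$$

In the interior, $\det A=|\alpha|^2-|\beta|^2>0$, so $|\alpha|\ge|\beta|$ on all of $M$. At a boundary point, $A$ sends the inward vector $-z$ to a nonzero vector on the ray which that point represents. Hence $\alpha$ vanishes nowhere on $M$. Also, whenever $Av\ne0$, the angle between $Av$ and $\alpha v$ is less than $\pi/2$.

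On a circle of rays, $-z$ has degree $0$ and $A(-z)$ has degree $1$, so $\alpha$ has degree $1$. Therefore $\alpha e^{-2\pi \mathrm is}$ has a continuous argument on $M$, which is bounded by compactness. Over $n$ returns this gives, uniformly,

$$\Delta\Theta=\Delta\arg\big(Dh_s(z)v\big)+2\pi n+O(1).$$

Choose $\varepsilon>0$ with $2\pi+\varepsilon<\kappa$. By the definition of $\kappa$ for large $n$, and by compactness for small $n$, every tangent vector turns by at least $\varepsilon n-C$ in $n$ returns. By Lemma 1, the winding of any two distinct interior points over $n$ returns satisfies

$$W_n(z,w)\ge\varepsilon n-C.\tag{2}$$

**(R1).** For $p,q\notin\gamma_0$, Lemma 2 gives

$$2\pi\operatorname{lk}(a,b)=\sum_{0\le i<m,\ 0\le j<n}W_1(h^iz,h^jw)+O(m+n).$$

Split the sum into its $m+n-1$ diagonals $i-j=\text{const}$. A diagonal with $r$ terms sums to a value of $W_r$. By (2),

$$2\pi\operatorname{lk}(a,b)\ge\varepsilon mn-O(m+n),$$

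which proves (R1) in this case. If $p\in\gamma_0$, then $\operatorname{lk}(a,b)$ is the number of turns of $a$ along $\gamma_0$ times the intersection number of $b$ with $\Sigma$. This is positive and of order $TS$.

**(R2).** Let $z$ be an interior point of minimal period $n$. Applying (2) to large multiples of $n$ shows that $W_n(z,h^jz)>0$ for $0<j<n$. The push-off in a constant direction therefore has linking number $\frac1{2\pi}\sum_{0<j<n}W_n(z,h^jz)\ge0$ with the orbit. The rotation in this framing is at least $\varepsilon n/2\pi$. Now apply (1).

Along $\gamma_0$ the Seifert framing is given by $\Sigma$. Rotation relative to it is measured by $s$ on $\partial M$, and $ds(X)>0$. ∎

## 4. Proof of Theorem B

Scale the metric so that $k^2\le K\le1$, where $k=\sqrt\delta$. Until §4.4 we assume only $k>1/2$. We use three classical facts.

- **(G1)** There is a simple closed geodesic $c$ (Lusternik–Schnirelmann). Its length satisfies $L\le2\pi/k$ (Toponogov; see [ABHS, Theorem A.12]).
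- **(G2)** The injectivity radius is at least $\pi$ [K, Theorem 2.6.9]. So a geodesic loop, or a pair of distinct geodesic arcs with the same endpoints, has total length at least $2\pi$.
- **(G3)** On each side of $c$, the function $f=\sin(k\operatorname{dist}(\cdot,c))$ satisfies $f''+k^2f\le0$ weakly along geodesics [P, Theorem 3.3.1]. By Sturm comparison, no geodesic avoids $c$ for longer than $\pi/k$.

### 4.1 Chords

The curve $c$ cuts every other geodesic into arcs, which we call *chords*. A chord on a given side is determined by its starting point $c(\sigma)$ and its angle $\theta\in(0,\pi)$ with $\dot c$. Its length satisfies $\ell\le\pi/k<2\pi$, so its endpoints are distinct. Let $\eta\in(0,L)$ be the length of the forward arc of $c$ from its start to its end.

As $\theta\to0$ or $\pi$, the signed distance of the geodesic from $c$, divided by $\sin\theta$, converges in $C^1$ to a nonzero Jacobi field. So the chord converges to the arc of $c$ ending at the first conjugate point, as Birkhoff observed [B]. Thus $\ell$ and $\eta$ extend continuously to $\theta\in[0,\pi]$, with

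$$\eta=\ell\ \text{ at }\theta=0,\qquad \eta=L-\ell\ \text{ at }\theta=\pi.\tag{3}$$

**Lemma 3.** *We have $\ell\ge\pi$ and $|\eta/L-\tfrac12|\le1-k$.*

*Proof.* By (G2) and (G1), both $\eta$ and $L-\eta$ are at least $2\pi-\pi/k\ge(k-\frac12)L$. This is the second claim.

At $\theta=0,\pi$ we have $\ell\ge\pi$, since $K\le1$. So if $\min\ell<\pi$, the minimum is attained at a genuine chord. By (G2), all nearby pairs of points of $c$ are joined by nearby chords, and these are minimising. The first variation shows that the shortest chord is orthogonal to $c$ at both ends. Its parallel normal variation, with ends sliding on $c$, has second variation $-\int K<0$. Some nearby chord is therefore shorter, a contradiction. ∎

### 4.2 Mercator coordinates

The loop $\dot c$, like a fibre, generates $\pi_1(T^1S^2)=\mathbb Z/2$. So $\pm\dot c$ lift to orbits $\gamma_\pm\subset S^3$ of period $2L$. The unit vectors crossing $c$ to the left and to the right lift to two annuli $A_0,A_1$, with coordinates $\sigma\in\mathbb R/2L\mathbb Z$ and $\theta\in(0,\pi)$. We make the two coordinates $\sigma$ agree on $\gamma_+$. They then differ by $L$ on $\gamma_-$.

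Identify each annulus with $\mathbb C/\mathbb Z$ by

$$z=x+\mathrm iy=\frac1{2L}\Big(\sigma+\frac{\mathrm i}k\log\tan\frac\theta2\Big).$$

The contact form restricts to $\cos\theta\,d\sigma$ on both annuli, so $(X,\partial_x,\partial_y)$ is positively oriented. Following chords gives maps $A_0\to A_1\to A_0$. By continuity from $\theta=0$, they lift to diffeomorphisms $F_0,F_1$ of $\mathbb C$ with

$$x(F_jz)=x(z)+\frac{\eta}{2L},\qquad y(F_jz)\to\pm\infty\iff y(z)\to\pm\infty.\tag{4}$$

**Lemma 4.** *Every secant or tangent quotient of $F_j$ has an argument in $[-(1-k)\pi,\ \pi)$.*

*Proof.* A tangent vector to $A_0$ gives a Jacobi field whose normal component has initial data $(J,J')=(-\sin\theta\,d\sigma,\ d\theta)$. On $A_1$ both signs are reversed. Hence

$$\zeta:=-J+\mathrm iJ'/k=\pm2L\sin\theta\;dz,$$

with opposite signs at the two ends of a chord. From $J''=-KJ$ we get

$$(\arg\zeta)'=k\,\frac{KJ^2+J'^2}{k^2J^2+J'^2}\ge k.\tag{5}$$

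The same calculation shows that $-J+\mathrm iJ'$ turns at rate at most $1$. It therefore makes less than a full turn along a chord, and so does its linear image $\zeta$. Since $\ell\ge\pi$, the vector $\zeta$ turns by an angle in $[k\pi,2\pi)$. Subtracting $\pi$ for the change of sign proves the claim for tangents. Lemma 1 gives it for secants. ∎

### 4.3 A linking formula

By Lemma 4, the maps $(1-t)\,\mathrm{id}+tF_j$ are embeddings for $0\le t\le1$. Send the point at fraction $t$ of the chord starting at $z\in A_j$ to

$$\Big(\frac{j+t}2,\ (1-t)z+tF_jz\Big)\in\mathbb R/\mathbb Z\times\mathbb C/\mathbb Z.$$

Orbits become piecewise linear strands. During each chord, the vector between two strands turns by at least $-(1-k)\pi$. So does a tangent vector.

Compose with the embedding into the unit sphere of $\mathbb C^2$ given by

$$(s,x+\mathrm iy)\mapsto\big(e^{2\pi \mathrm ix},\ e^{y+2\pi \mathrm i(s-x)}\big)\big/\sqrt{1+e^{2y}}.$$

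By (3), $x$ tends to the normalised time coordinate of $\gamma_+$ as $y\to-\infty$, and $s-x$ tends to that of $\gamma_-$ as $y\to+\infty$. The composite thus extends to a continuous injection $S^3\to S^3$, hence a homeomorphism. It preserves orientation, since $dx\wedge dy\wedge d(s-x)=ds\wedge dx\wedge dy$. It takes $\gamma_\pm$ to the coordinate circles, so $\operatorname{lk}(\gamma_+,\gamma_-)=1$.

A loop of degree $m$ in $s$ and degree $d$ in $x$ links $\gamma_-$ exactly $d$ times and $\gamma_+$ exactly $m-d$ times. This settles the two special orbits.

- For a closed-up orbit arc, Lemma 3 makes both numbers at least $(k-\frac12)m-O(1)$. So (R1) holds when $p\in\gamma_\pm$.
- The push-off of $\gamma_+$ along $A_0$ has $m=0$ and $d=1$, hence linking number $-1$. This framing has constant $\arg\zeta$, so by (5) the rotation in it is at least $2Lk/2\pi\ge2k$. By (1), the Seifert rotation is at least $2k-1>0$. The orbit $\gamma_-$ is symmetric.

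Now let $a,b$ be disjoint closed braids of degrees $(m,d)$ and $(n,d')$. Project them to the $(s,x)$-torus. Give a crossing the sign $+1$ if the vector between the strands turns counterclockwise there, and $-1$ otherwise.

Lower $a$ to $\gamma_+$ and raise $b$ to $\gamma_-$. The linking number becomes $d(n-d')$. On the way we switch exactly the crossings where $a$ was above $b$, and each switch subtracts the sign of that crossing. Exchanging the roles of $a$ and $b$ and adding gives

$$2\operatorname{lk}(a,b)=d(n-d')+d'(m-d)+\text{(signed number of crossings)}.$$

To break ties, we always shift the second braid to the right by an amount tending to $0$. The *crossing number* of a moving nonzero vector is its signed number of passages through the imaginary axis, after this shift. It is additive in time, and

$$\text{a vector that turns by more than }-\pi\text{ has crossing number at least }-1.\tag{6}$$

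Let $G=F_1F_0$ be the return map and put $\rho(z)=x(Gz)-x(z)$. Lemma 3 gives $|\rho-\frac12|\le1-k$. Let $\chi(z,w)$ be the sum over $l\in\mathbb Z$ of the crossing numbers, during one return, of the vector from the strand of $z$ to the strand of $w+l$. Put $\chi(z,z)=0$ and

$$\Omega(z,w)=\rho(z)+\rho(w)-2\rho(z)\rho(w)+\chi(z,w).$$

By Lemma 2, the loops in (R1) satisfy

$$2\operatorname{lk}(a,b)=\sum_{0\le i<m,\ 0\le j<n}\Omega(G^iz,G^jw)+O(m+n).\tag{7}$$

For $z\in\mathbb C/\mathbb Z$ of minimal period $n$, formula (1) with the framing $\partial_x$ gives

$$2\cdot\text{Seifert rotation}\ \ge\sum_{0\le i,j<n}\Omega(G^iz,G^jz)-2(1-k)n.\tag{8}$$

### 4.4 Five chords at a time

Assume now that $k>4/5$. Then

$$\rho(z)+\rho(w)-2\rho(z)\rho(w)=\tfrac12-2\big(\rho(z)-\tfrac12\big)\big(\rho(w)-\tfrac12\big)\ge0.42.$$

Follow two strands through at most five consecutive chords. Their horizontal separation varies by at most $5(1-k)<1$, so at most one translate $l$ produces crossings. The corresponding vector turns by at least $-5(1-k)\pi>-\pi$. By (6), the signed number of crossings is at least $-1$.

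A diagonal of (7) with $r$ terms covers $2r$ chords, so along it $\sum\chi\ge-0.4r-1$. Summing over the diagonals,

$$2\operatorname{lk}(a,b)\ge0.02\,mn-O(m+n).$$

This proves (R1).

In (8), each of the $n-1$ nontrivial cyclic diagonals has $\sum\chi\ge-0.4n$, as one sees by running around it many times. The right side of (8) is thus at least $0.42n^2-0.4n(n-1)-0.4n>0$. This proves (R2). ∎

## 5. Supplement: proof of Theorem C

Assume only $k>1/2$. Everything in §§4.1–4.3 still applies. During one return, the vector between two strands turns by at least $-2(1-k)\pi>-\pi$.

### 5.1 A non-negative summand

To a pair $(z,w)$ associate the arcs $I=[x(z),x(Gz)]$ and $I'=[x(w),x(Gw)]$ of $\mathbb R/\mathbb Z$, the second with the tie-breaking shift. Let $N=1$ if one arc contains the other, and $N=0$ otherwise. Let $E=1-|I\triangle I'|$ if their endpoints interlace, and $E=0$ otherwise.

By (6), each crossing number in $\chi$ is at least $-1$. It is odd exactly when the lifted intervals are nested, which happens for $N$ translates. So $\chi+N\ge0$, and

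$$\omega:=\chi+N+E\ge0.$$

Define $g_I(\xi)=\xi-\operatorname{mid}(I)$ on $I$, and $g_I(\xi)=\operatorname{mid}(I^c)-\xi$ on the complementary arc $I^c$, measuring along the arc in question. Let $g_I[I']$ be its value at the end of $I'$ minus its value at the start. There are four relative positions, up to symmetry.

| Position | $g_{I'}[I]$ | $g_I[I']$ |
|---|---|---|
| $I\subset I'$ | $\lvert I\rvert$ | $1-\lvert I'\rvert$ |
| disjoint | $-\lvert I\rvert$ | $-\lvert I'\rvert$ |
| covering the circle | $\lvert I\rvert-1$ | $\lvert I'\rvert-1$ |
| interlaced | $\frac12-\lvert I\triangle I'\rvert$ | $\frac12-\lvert I\triangle I'\rvert$ |

In every case,

$$|I\triangle I'|+g_{I'}[I]+g_I[I']=N+E.$$

Sum this over the pairs $(G^iz,G^jw)$. The $g$-terms telescope. The arcs $I_i$ cover almost every point of the circle $\sum|I_i|+O(1)$ times, and likewise for the $I'_j$. Hence

$$\sum|I_i\cap I'_j|=\sum|I_i||I'_j|+O(m+n).$$

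It follows that $\sum\Omega=\sum\omega+O(m+n)$, with no error for periodic orbits. So (7) and (8) hold with $\omega$ in place of $\Omega$.

Since $\omega(z,z)=1$, the right side of (8) is at least $(2k-1)n>0$. This proves (R2). For strict positivity in (R1) we need one more lemma.

### 5.2 Slopes increase

**Lemma 5.** *Let $P,Q\subset\mathbb C$ be finite and nonempty, with $P$ strictly left of $Q$ and $GQ$ strictly left of $GP$. Suppose every pair in $P\times Q$ has crossing number $-1$ during one return. Then the slope from any rightmost point of $P$ to any leftmost point of $Q$ is less than the slope from any rightmost point of $GQ$ to any leftmost point of $GP$.*

*Proof.* Write $-G=H_1H_0$, where $H_0(z)=\mathrm iF_0(z)$ and $H_1(z)=-F_1(-\mathrm iz)$. The secant quotients of $H_j$ are $\mathrm i$ times those of $F_j$. By Lemma 4 and (4), each $H=H_j$ has two properties.

1. Every secant quotient has an argument in $(0,2\pi)$.
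2. As $u$ moves vertically down, $x(Hu)\to+\infty$. As $Hu$ moves vertically up, $x(u)\to+\infty$. The opposite motions give $-\infty$.

Among pairs with $x(u)<x(v)$ and $x(Hu)<x(Hv)$, call $(u,v)$ *rising* if $H$ increases its slope. By property 1 the slope is never preserved, so being rising is locally constant among such pairs.

For a pair in $P\times Q$, the argument of $v-u$ starts in $(-\pi/2,\pi/2)$. It increases under $H_0$ and again under $H_1$. It ends below $\pi/2$, because the crossing number is $-1$. So the pair is rising for $H_0$, and its image is rising for $H_1$. It now suffices to apply the following claim twice.

*Claim.* Suppose all pairs in $P\times Q$ are rising for $H$. Let $z$ and $Hz'$ be rightmost in $P$ and $HP$. Let $w$ and $Hw'$ be leftmost in $Q$ and $HQ$. Then $\operatorname{slope}(z,w)<\operatorname{slope}(Hz',Hw')$.

To prove it, move $u$ down from $z$ until first $x(Hu)=x(Hz')$, reaching $u_1$. Separately, move $Hu$ up from $Hz'$ until first $x(u)=x(z)$, reaching $u=u_2$. Both paths end, by property 2, and both stay in $\{x(u)\le x(z),\ x(Hu)\le x(Hz')\}$.

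One of $u_1,u_2$, call it $u$, satisfies both $y(u)\le y(z)$ and $y(Hu)\ge y(Hz')$. Otherwise $u_2-u_1$ and $Hu_2-Hu_1$ would both point straight up, contrary to property 1.

Symmetrically, a path from $Q$ inside $\{x(v)\ge x(w),\ x(Hv)\ge x(Hw')\}$ leads to a point $v$ at or directly above $w$, with $Hv$ at or directly below $Hw'$. By continuity $(u,v)$ is rising. Hence

$$\operatorname{slope}(z,w)\le\operatorname{slope}(u,v)<\operatorname{slope}(Hu,Hv)\le\operatorname{slope}(Hz',Hw').\qquad∎$$

### 5.3 Strict positivity

Two ergodic measures as in (R1), neither carried by $\gamma_\pm$, induce ergodic $G$-invariant probability measures $\mu,\nu$ on $\mathbb C/\mathbb Z$. The function $\omega$ is bounded and Borel. By the Dunford–Zygmund ergodic theorem [Kr, §6.1], its averages over $m\times n$ rectangles converge almost everywhere to $\iint\omega\,d\mu\,d\nu$ as $m,n\to\infty$.

By (7), it suffices to show that this integral is nonzero. Suppose it vanishes. Then there are two distinct orbits, recurrent in both time directions, with $\omega=0$ on all pairs of their points. On these pairs $E=0$, and nested lifts have crossing number $-1$.

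*The two orbits share no $x$-coordinate.* Suppose $x(z)=x(w)$. Arcs with the same start, or the same end, are either nested or have $E>0$. So the vertical vector $w-z$ has crossing number $-1$ in both the preceding and the following return. Its argument goes from above $\pi/2$, to $\pm\pi/2$, to below $-\pi/2$. One of these two steps turns by less than $-\pi$, which is impossible.

*The two orbits are separated.* There are now no ties, so $E=0$ means that no arcs interlace. The two inscribed polygonal lines joining successive $x$-coordinates on the circle are therefore disjoint, and their vertices lie in complementary arcs. Choose lifts $z_i,w_j\in\mathbb C$ of the successive orbit points with

$$x(z_i)<x(w_j)<x(z_{i'})+1\quad\text{for all }i,i',j.$$

Since $0<\rho<1$, we have $Gz_i=z_{i+1}$ if $x(z_{i+1})>x(z_i)$, and $Gz_i=z_{i+1}+1$ if $x(z_{i+1})<x(z_i)$. Equality does not occur. The same holds for the $w_j$.

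*Extreme points give a contradiction.* Choose a finite interval of indices on which $x(z_i)$ attains its minimum and maximum at interior indices. If the sequence takes only two values, it alternates and any four consecutive indices will do. Otherwise take three distinct values. By recurrence, some interval contains the outer two and has both end values close to the middle one.

Call the points attaining the minimum and maximum $z_-,z_+$, and their predecessors in the sequence $z_-',z_+'$. Define $w_\pm,w_\pm'$ likewise.

Apply Lemma 5 to $P=\{z_+,z_-'\}$ and $Q=\{w_-,w_+'\}$. Here $GP$ consists of points $z_i+1$, with $z_-+1$ leftmost, and $GQ$ consists of points $w_j$, with $w_+$ rightmost. All four pairs reverse their horizontal order, so they are nested and have crossing number $-1$. We get

$$\operatorname{slope}(z_+,w_-)<\operatorname{slope}(w_+,z_-+1).$$

Applying Lemma 5 instead to $P=\{w_+,w_-'\}$ and $Q=\{z_-+1,z_+'+1\}$ gives the reverse strict inequality. This contradiction proves (R1), and with it Theorem C. ∎
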